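\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\ip}[1]{\langle #1\rangle}

\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
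\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Question}[Theorem]{Question}
\numberwithin{equation}{section}

\begin{document}

\title[Singular values and multiplicative chaos]{An inverse spectral theorem for weighted composition operators and the law of multiplicative chaos}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the inverse spectral problem for the restriction operator from the Hardy space $H^2(\D)$ to $L^2$ of a measure on an interior circle, which covers the moduli of weighted composition operators whose symbol maps conformally onto an interior disk.
The gaps between singular values, with one phase for each gap, give global canonical coordinates on the space of measures, and they obey a strong Szeg\H{o} sum rule.
For the multiplicative chaos of the Gaussian free field with Dirichlet boundary condition, these coordinates are independent Gaussians, and the rescaled singular values form exactly a Poisson process.
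This determines the law of the chaos and gives a closed form for its total mass, a one-parameter extension of the Fyodorov-Bouchaud formula.
\end{abstract}
\maketitle

\section{Introduction}

Singular values of weighted composition operators enter two-dimensional quantum field theory through the second quantization of Hardy spaces \cite{PT} and through modular nuclearity \cite{LLQR}.
In the first setting, Putinar and Tener studied the operators $W_\varphi f=(\varphi')^{1/2}\, f\circ\varphi$ by identifying their moduli with those of restriction operators.
They estimated the singular values, extended the theorem of Fisher and Micchelli \cite{FM} on their simplicity, and asked what the singular values and the modulus $\abs{W_\varphi}$ mean.
The boundedness required by the field theory has since been established for all smooth annuli in the Virasoro setting \cite{HT}.
We take up the question of meaning, and answer it completely when the inner domain is a round disk and the weight is arbitrary.
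The singular values turn out to be the action variables of an integrable system, and the Gaussian free field is a Gibbs state of that system.

Fix $0<r<1$ and put $q=r^2$.
Let $m$ be normalized arclength on the unit circle $\T$, and let $\cM$ be the space of finite positive measures on $\T$ with infinite support, in the weak topology.
For $\mu\in\cM$, let $s_1\ge s_2\ge\cdots$ be the singular values of the restriction operator
$$
R_\mu:H^2(\D)\to L^2(\mu),\qquad (R_\mu f)(z)=f(rz).
$$
We will define complex numbers $\zeta_n=\zeta_n(\mu)$, $n \ge 1$, with
$$
\abs{\zeta_n}^2=2\log\frac{r s_n}{s_{n+1}},
$$
whose arguments are those of suitably normalized eigenfunctions of $\abs{R_\mu}$ at the origin.
Let $\cK$ be the Fourier multiplier on $\T$ with symbol $-i\sgn(k)(1-q^{|k|})$.
Our deterministic results are Theorems \ref{thmInverse}, \ref{thmSumRule} and \ref{thmCanonical} and Corollary \ref{corFlow}, which we collect here.

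\begin{thmalpha}\label{thmA}
The following hold for every $0<r<1$.
\begin{enumerate}
\item The map $\mu\mapsto(s_1,\zeta_1,\zeta_2,\dots)$ is a homeomorphism of $\cM$ onto $(0,\infty)\times\C^{\N}$.
In particular, a positive sequence is the singular value sequence of some $R_\mu$ if and only if $s_{n+1}\le rs_n$ for all $n$.
\item The sum $\sum n\abs{\zeta_n}^2$ is finite if and only if $d\mu=e^v\,dm$ with $v$ in the Sobolev space of order $1/2$, and then
$$
\sum_{n\ge1}n\abs{\zeta_n}^2=\sum_{k\ge1}\frac{k\abs{\hat v(k)}^2}{1-q^k}.
$$
\item The $\zeta_n$ are canonical coordinates for the Poisson bracket defined by $\cK$ in the variable $v$.
They linearize the equation $\partial_tu=u\,\cK u$, which has a unique global solution in $\cM$ for every initial measure in $\cM$.
\end{enumerate}
\end{thmalpha}

Now take the Gaussian free field on $\D$ with Dirichlet boundary condition, restrict it to the circle of radius $r$, subtract its average, and multiply by $\sqrt{2a}$.
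The result is the centered Gaussian field $X$ on $\T$ with
\begin{equation}\label{eqnCovariance}
\E\, X(z)X(w)=2a\log\frac{\abs{1-qz\overline w}}{\abs{1-z\overline w}} .
\end{equation}
In the subcritical range $0<a<1$, its multiplicative chaos is the random measure formally given by $dM=e^{X-\frac12\E X^2}dm$.
Our main result, proved as Theorem \ref{thmChaos}, computes its law.

\begin{thmalpha}\label{thmB}
The coordinates $\zeta_n(M)$ are independent, rotation invariant complex Gaussians with $\E\abs{\zeta_n}^2=a/n$.
The singular values of $R_M$ are
$$
s_n^2=\frac{(1-q)^{-a}}{\Gamma(1-a)}\,q^{n-1}\,T_n^{-a},\qquad n\ge1,
$$
where $T_1<T_2<\cdots$ is a Poisson process of unit intensity on $(0,\infty)$.
Consequently
\begin{equation}\label{eqnMass}
M(\T)=\frac{(1-q)^{1-a}}{\Gamma(1-a)}\sum_{n\ge1}q^{n-1}\,T_n^{-a}.
\end{equation}
\end{thmalpha}

Exact laws of multiplicative chaos are rare.
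At $q=0$, where the boundary of the disk has receded to infinity, only the first term of \eqref{eqnMass} remains.
This is the formula predicted by Fyodorov and Bouchaud \cite{FB} and proved by Remy \cite{Remy} using Liouville conformal field theory; see \cite{RZ} for an interval.
Also at $q=0$, Chhaibi and Najnudel \cite{CN} found the law of the whole measure by showing that its Verblunsky coefficients are independent, and their theorem is the closest precedent for ours.
The model with $q>0$ was studied by Cao, Rosso and Santachiara \cite{CRS}, who proposed a description of its total mass by non-rigorous methods.
We know of no earlier proof of an exact law in this case, and the Poisson description appears to be new.
Our proof does not use the case $q=0$, Liouville theory, or random matrices.
It rests on Theorem \ref{thmA} and one Gaussian integration by parts.

Theorem \ref{thmA} interpolates between two known theories.
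As $q\to0$, its three parts become Verblunsky's theorem, the sharp strong Szeg\H{o} theorem of Golinskii and Ibragimov (see \cite{Simon}), and the Ablowitz-Ladik form of the bracket on Verblunsky coefficients (see \cite{KN}).
In the formal limit $q\to1$ one obtains the Birkhoff coordinates of G\'erard and Kappeler \cite{GK} for the Benjamin-Ono equation, on which our definition of $\zeta_n$ is modelled.
The bracket, the equation $\partial_tu=u\,\cK u$ and its rational solutions are due to Shiraishi and Tutiya (see \cite{ST}).
For finitely supported $\mu$, the operator $R_\mu R_\mu^*$ is essentially the Lax matrix of the trigonometric Ruijsenaars-Schneider system, whose action-angle variables were found in \cite{Rui}.
Finally, the idea of solving an inverse problem by building an abstract shift operator is borrowed from the theory of Hankel operators \cite{MPT}.

Section \ref{secInverse} defines the coordinates and solves the inverse problem.
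Section \ref{secSecond} proves the sum rule and deduces a sharp bound for second quantized operators, which also covers tangent disks.
Section \ref{secPoisson} computes the Poisson brackets, and Section \ref{secChaos} applies them to multiplicative chaos.

\section{Singular values of restriction operators to a circle}\label{secInverse}

Write $H^2=H^2(\D)$, with the inner product of $L^2(m)$, and let $S$ be multiplication by $z$.
For any finite positive measure $\mu$ on $\T$, put $L=L_\mu=R_\mu^*R_\mu$.
If $Wf(z)=\psi(z)f(rz)$ with $\psi\in H^2$, then $W^*W=L_\mu$ for $d\mu=\abs{\psi}^2dm$.
Since $W_\sigma$ is unitary for each automorphism $\sigma$ of $\D$, this accounts for every weighted composition operator whose symbol maps $\D$ conformally onto a disk with closure in $\D$.

In terms of the moments $c_k=\int z^k\,d\mu$ we have $\ip{Lz^j,z^k}=r^{j+k}c_{j-k}$.
Writing $\lambda_n=s_{n+1}^2$, $n\ge0$, for the eigenvalues of $L$, we obtain
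\begin{equation}\label{eqnBasic}
S^*LS=qL,\qquad \mu(\T)=(1-q)\sum_{n\ge0}\lambda_n .
\end{equation}

Let $\cH^s$ be the real Sobolev space of order $s$ on $\T$.
For $s\ge1$, the topology of $\cH^{-s}$ induces the weak topology on positive measures.
The $k$th diagonal of the matrix of $L$ has trace norm $r^{|k|}\abs{c_k}/(1-q)$, so $\mu\mapsto L_\mu$ extends to a bounded linear map from $\cH^{-s}$ to the self-adjoint trace class operators.
In particular each $\lambda_n$ is continuous, and $\cM_N=\{\mu\ge0:\lambda_N>0\}$ is open among positive measures.
It consists of the measures with more than $N$ points of support, so $\cM=\bigcap_N\cM_N$.
For $\mu\in\cM$ the operator $L$ is injective, by the identity theorem.

We will twice use Cramer's rule: if $L$ is trace class, $e$ is a unit vector, and $L'$ is the compression of $L$ to $e^\perp$, then
\begin{equation}\label{eqnCramer}
\ip{(1-tL)^{-1}e,e}=\frac{\det(1-tL')}{\det(1-tL)} .
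\end{equation}

\begin{Proposition}\label{propGaps}
We have $\lambda_n\le q\lambda_{n-1}$ for $n\ge1$.
If $\lambda_n>0$ and $f_n$ is a corresponding unit eigenvector, then
\begin{equation}\label{eqnWeights}
\abs{f_n(0)}^2=w_n:=(1-q)\prod_{k\ne n}\frac{\lambda_n-q\lambda_k}{\lambda_n-\lambda_k}.
\end{equation}
Here $w_0>0$.
For $n\ge1$, we have $w_n=0$ if and only if $\lambda_n=q\lambda_{n-1}$, and then $f_n$ is a multiple of $Sf_{n-1}$.
In all cases $\ip{Sf_{n-1},f_n}\ne0$.
\end{Proposition}

\begin{proof}
By \eqref{eqnBasic}, the compression of $L$ to $1^\perp=SH^2$ is unitarily equivalent to $qL$.
The min-max principle gives $\lambda_n\le q\lambda_{n-1}$, so the positive eigenvalues are simple.
Formula \eqref{eqnWeights} follows by comparing residues at $t=1/\lambda_n$ in \eqref{eqnCramer}, with $e=1$.
Every factor of the absolutely convergent product is positive, except that the one with $k=n-1$ vanishes when $\lambda_n=q\lambda_{n-1}$.

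In that case $f_n=Sg$ for some $g$, and $qLg=S^*Lf_n=\lambda_ng$.
Hence $g$ is a multiple of $f_{n-1}$.
Suppose instead that $\lambda_n<q\lambda_{n-1}$.
The vector $(L-q\lambda_{n-1})Sf_{n-1}$ is annihilated by $S^*$, so it is a constant $b$.
Since $q\lambda_{n-1}$ is not an eigenvalue, $b\neq0$, and therefore
$$
(\lambda_n-q\lambda_{n-1})\ip{Sf_{n-1},f_n}=b\,\overline{f_n(0)}\ne0. \qedhere
$$
\end{proof}

We may thus normalize the eigenvectors uniquely by
\begin{equation}\label{eqnNormalization}
f_0(0)>0,\qquad \ip{Sf_{n-1},f_n}>0 .
\end{equation}
For $n \ge 1$ and $\mu\in\cM_n$, define
$$
I_n=\log\frac{q\lambda_{n-1}}{\lambda_n}\ge0,\qquad \zeta_n=\sqrt{I_n}\,\frac{f_n(0)}{\abs{f_n(0)}},
$$
with $\zeta_n=0$ when $I_n=0$.
These numbers are unchanged when $\mu$ is multiplied by a positive constant.
Rotating $\mu$ by $e^{it}$ replaces $f_n(z)$ by $e^{int}f_n(e^{-it}z)$, and hence $\zeta_n$ by $e^{int}\zeta_n$.
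Reflecting $\mu$ in the real axis replaces $f_n(z)$ by $\overline{f_n(\overline z)}$, and hence $\zeta_n$ by $\overline{\zeta_n}$.

Call a function on an open set of positive measures \emph{smooth} if, for every $s\ge1$, it is locally the restriction of a $C^\infty$ function on an open subset of $\cH^{-s}$.
The functions $\lambda_n$ and $\zeta_n$ are smooth on $\cM_n$.
Indeed, the simple eigenvalues, their spectral projections $\Pi_n$, and the normalized eigenvectors depend smoothly on $L$.
Moreover $\zeta_n=\sqrt{J_n}\,f_n(0)$ by \eqref{eqnWeights}, where
$$
J_n=\frac{\log(q\lambda_{n-1})-\log\lambda_n}{q\lambda_{n-1}-\lambda_n}\cdot\frac{\lambda_{n-1}-\lambda_n}{1-q}\cdot\frac{\det(1-L^\perp/\lambda_n)}{\det(1-qL^\perp/\lambda_n)}
$$
and $L^\perp=L(1-\Pi_{n-1}-\Pi_n)$.
This expression is positive and smooth, including at points where $I_n=0$.

\begin{Theorem}\label{thmInverse}
The map $\Phi(\mu)=(\lambda_0,\zeta_1,\zeta_2,\dots)$ is a homeomorphism of $\cM$ onto $(0,\infty)\times\C^\N$ with the product topology.
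\end{Theorem}

\begin{proof}
By a \emph{model} we mean a triple $(L,S,e)$ on a Hilbert space $H$, in which $e$ is a unit vector, $S$ is an isometry with range $e^\perp$, and $L$ is a bounded, positive, injective operator with $S^*LS=qL$.
If $f$ lies in the range of every $S^n$, then $\ip{Lf,f}\le q^n\norm{L}\norm{f}^2$ for all $n$, so $f=0$.
Hence the vectors $S^ke$ form an orthonormal basis.
The matrix $r^{-j-k}\ip{LS^je,S^ke}$ is Toeplitz and positive definite.
By Herglotz's theorem, the model is therefore unitarily equivalent to $(L_\mu,S,1)$ on $H^2$ for a unique $\mu\in\cM$, whose moments are
\begin{equation}\label{eqnMoments}
c_k=r^{-k}\ip{LS^ke,e},\qquad k\ge0 .
\end{equation}
To prove that $\Phi$ is bijective, we must show that each choice of data comes from exactly one model, up to unitary equivalence.

The data prescribe the eigenvalues
$$
\lambda_n=\lambda_0\,q^n\exp\big(-\abs{\zeta_1}^2-\dots-\abs{\zeta_n}^2\big),
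$$
and hence the numbers $w_n\ge0$ in \eqref{eqnWeights}.
By partial fractions,
$$
\prod_{n\le N}\frac{1-tq\lambda_n}{1-t\lambda_n}=q^{N+1}+\sum_{n\le N}\frac{w_{n,N}}{1-t\lambda_n},
$$
where $w_{n,N}$ is given by \eqref{eqnWeights} with the product restricted to $k\le N$.
The factors with $k>n$ exceed $1$, so $w_{n,N}$ increases to $w_n$.
Letting $N\to\infty$, first at $t=0$ and then in general, we get
\begin{equation}\label{eqnPartialFractions}
\sum_n w_n=1,\qquad \sum_n\frac{w_n}{1-t\lambda_n}=\prod_n\frac{1-tq\lambda_n}{1-t\lambda_n}.
\end{equation}

Take a Hilbert space with orthonormal basis $(f_n)_{n\ge0}$, which is to be the normalized eigenbasis.
We are forced to put $Lf_n=\lambda_nf_n$ and to define $e$ by
$$
\ip{f_0,e}=\sqrt{w_0},\qquad \ip{f_n,e}=\sqrt{w_n}\,\zeta_n/\abs{\zeta_n},
$$
the latter being $0$ when $\zeta_n=0$, in which case $w_n=0$.
Then $e$ is a unit vector.
The compression $L'$ of $L$ to $e^\perp$ is positive and injective, and $\det(1-tL')=\prod(1-tq\lambda_n)$ by \eqref{eqnCramer} and \eqref{eqnPartialFractions}.
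So $e^\perp$ has an orthonormal basis of eigenvectors $g_n$ of $L'$, with simple eigenvalues $q\lambda_n$.

The operators $S$ that make $(L,S,e)$ a model are thus exactly those given by $Sf_n=\tau_ng_n$ with $\abs{\tau_n}=1$.
Proposition \ref{propGaps}, applied to any one of them, shows that $\ip{g_{n-1},f_n}\ne0$.
Exactly one choice of the $\tau_n$ therefore satisfies \eqref{eqnNormalization}, and $\Phi$ is bijective.

We have already seen that $\Phi$ is continuous.
If $\Phi(\mu_j)\to\Phi(\mu)$, then the masses $\mu_j(\T)\le\lambda_0(\mu_j)$ are bounded.
Any weak limit point $\nu$ of the $\mu_j$ has $\lambda_n(\nu)=\lambda_n(\mu)>0$ for all $n$.
Hence $\nu\in\cM$ and $\Phi(\nu)=\Phi(\mu)$, so $\nu=\mu$.
\end{proof}

\begin{Remark}\label{remExplicit}
The measures with given singular values form a torus, with one circle for each $n$ such that $s_{n+1}<rs_n$.
The inverse of $\Phi$ is explicit.
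If $\zeta_n=0$ then $Sf_{n-1}=f_n$, and otherwise $Sf_{n-1}$ is the normalized multiple of $(L-q\lambda_{n-1})^{-1}e$ with positive $f_n$-component.
The moments of $\mu$ are then given by \eqref{eqnMoments}.
\end{Remark}

\section{Sum rules and second quantization}\label{secSecond}

By \cite[Lem. 3.3]{PT}, the $N$th exterior power of a bounded operator $W$ has norm $s_1(W)\cdots s_N(W)$, and the norm of its second quantization $\Lambda(W)$ is the supremum of these products over $N \ge 0$.
We now compute the asymptotics of the products for $R_\mu$.
Put
$$
\fg(\mu)=\exp\int\log\frac{d\mu}{dm}\,dm,\qquad \cE(v)=\sum_{k\ge1}\frac{k\abs{\hat v(k)}^2}{1-q^k},
$$
where $d\mu/dm$ is the density of the absolutely continuous part.
Asymptotics like the first assertion below go back to Parfenov \cite{Par}.

\begin{Theorem}\label{thmSumRule}
For $\mu\in\cM$, the sequence $q^{-n}\lambda_n$ decreases to $\fg(\mu)$.
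The sum $\sum nI_n$ is finite if and only if $d\mu=e^v\,dm$ with $v\in\cH^{1/2}$, and then
$$
\sum_{n\ge0}\log\frac{\lambda_n}{\fg(\mu)\,q^n}=\sum_{n\ge1}nI_n=\cE(v).
$$
\end{Theorem}

We begin with the measures having finitely many non-zero coordinates.
Let $\cQ_N$ be the set of polynomials $Q(z)=\prod_{j=1}^N(1-\overline{b_j}z)$ with $b_j\in\D$.
For such $Q$ put
$$
v_Q(z)=\log\abs{\frac{Q(qz)}{Q(z)}}^2,\qquad B_Q(z)=\prod_{j=1}^N\frac{z-rb_j}{1-r\overline{b_j}z}.
$$
The function $v_Q$ has mean zero on $\T$, and for $z \in \T$ and $k\ge1$,
\begin{equation}\label{eqnBlaschke}
\abs{B_Q(rz)}^2=q^Ne^{-v_Q(z)},\qquad \hat v_Q(k)=\frac{1-q^k}{k}\sum_j\overline{b_j}^{\,k}.
\end{equation}
Every real trigonometric polynomial $v$ of mean zero is a limit of functions $v_Q$ in $C^\infty(\T)$.
To see this, take for $Q$ the Taylor polynomials of the entire function $\exp\big(-\sum_{k\ge1}\hat v(k)z^k/(1-q^k)\big)$.

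\begin{Lemma}\label{lemFiniteGap}
A measure $\mu\in\cM$ has $\zeta_n=0$ for all $n>N$ if and only if $d\mu=\fg\, e^{v_Q}dm$ with $\fg>0$ and $Q\in\cQ_N$.
In this case $\lambda_n=\fg q^n$ for $n\ge N$, and $\sum nI_n=\cE(v_Q)$.
\end{Lemma}

\begin{proof}
Suppose that $\zeta_n=0$ for $n>N$, and put $B=f_N$.
By Proposition \ref{propGaps}, $f_{N+j}=z^jB$ for $j\ge0$.
These functions are orthonormal and span a subspace of codimension $N$, so $B$ is a Blaschke product of degree $N$.
They are also orthogonal for the form defined by $L$, which means that $\abs{B(rz)}^2d\mu=\lambda_N\,dm$.
As $\mu$ is finite, $B$ has no zeros of modulus $r$.
For a polynomial $g$, the identity $\ip{Lg,B}=\lambda_N\ip{g,B}$ now says that $g/B$ has the same mean on the circles of radii $r$ and $1$.
By the residue theorem, $B$ has no zeros between these circles.
So $B$ is a unimodular multiple of some $B_Q$, and \eqref{eqnBlaschke} gives the form of $\mu$.

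Conversely, let $d\mu=\fg e^{v_Q}dm$ and $B=B_Q$.
For a polynomial $g$, the Laurent expansion of $g/B$ on $r\le\abs z\le1$ gives
$$
\ip{Lz^jB,g}=\fg q^N\int(rz)^j\,\overline{(g/B)(rz)}\,dm=\fg q^{N+j}\ip{z^jB,g}.
$$
Thus $z^jB$ is an eigenvector with eigenvalue $\fg q^{N+j}$.
By Proposition \ref{propGaps} there is no room for further eigenvalues among these.
The eigenvalues on $K=H^2\ominus BH^2$ are therefore $\lambda_0,\dots,\lambda_{N-1}$, and $\lambda_n=\fg q^n$ for $n\ge N$.

The space $K$ has the basis $z^j/Q(rz)$, $0\le j<N$.
Its Gram matrix in $H^2$ is the $N\times N$ Toeplitz matrix of $\abs{Q(rz)}^{-2}$.
Its Gram matrix for $L$ is the Toeplitz matrix of $\abs{Q(z)}^{-2}$, with the $(j,k)$ entry multiplied by $\fg r^{j+k}$.
The $N\times N$ Toeplitz determinant of $\abs Q^{-2}$ equals $\prod_{j,k}(1-b_j\overline{b_k})^{-1}$.
(For distinct $b_j$, pass to the basis $(1-\overline{b_j}z)^{-1}$ and use Cauchy's determinant; the general case follows by continuity.)
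Taking the ratio of the two Gram determinants,
$$
\prod_{n<N}\frac{\lambda_n}{\fg q^n}=\prod_{j,k}\frac{1-qb_j\overline{b_k}}{1-b_j\overline{b_k}} .
$$
The logarithm of the left side is $\sum nI_n$, and that of the right side is $\cE(v_Q)$ by \eqref{eqnBlaschke}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmSumRule}]
Let $\mu_N$ be obtained from $\mu$ by setting $\zeta_n=0$ for $n>N$.
Then $\mu_N\to\mu$ by Theorem \ref{thmInverse}.
By the lemma, $d\mu_N=q^{-N}\lambda_Ne^{v_N}dm$, where $v_N$ has mean zero and $\cE(v_N)=\sum_{n\le N}nI_n$.

Szeg\H{o}'s theorem states that $\fg(\mu)=\inf\int\abs p^2d\mu$ over polynomials with $p(0)=1$.
So $\fg$ is upper semicontinuous, and $\lim q^{-N}\lambda_N\le\fg(\mu)$.
The inequality $q^{-n}\lambda_n\ge\fg$ holds for the measures of the lemma, hence by uniform approximation for all continuous positive densities.
Apply it to the Poisson means of $\mu$.
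They converge to $\mu$, and their geometric means are at least $\fg(\mu)$ by Jensen's inequality.
This proves the first assertion.

Next recall the Lebedev-Milin inequality
$$
\log\int e^v\,dm\le\hat v(0)+\sum_{k\ge1}k\abs{\hat v(k)}^2 .
$$
If $v_j\to v$ weakly in $\cH^{1/2}$, then $v_j \to v$ in $L^2$ and the $e^{v_j}$ are bounded in $L^2$, so $e^{v_j}\to e^v$ in $L^1$.

Suppose $\sum nI_n<\infty$.
Then $q^{-N}\lambda_N$ has a positive limit and a subsequence of the $v_N$ converges weakly in $\cH^{1/2}$.
Hence $d\mu=e^vdm$ with $\cE(v)\le\sum nI_n$.
Conversely, if $d\mu=e^vdm$ with $v\in\cH^{1/2}$, approximate $v-\hat v(0)$ in norm by functions $v_Q$.
Lemma \ref{lemFiniteGap} and Fatou's lemma give $\sum nI_n\le\cE(v)$.
The remaining equality follows from $\log(\lambda_n/\fg q^n)=\sum_{k>n}I_k$.
\end{proof}

In the next statement $\varphi(\D)$ may touch the unit circle, so that the operator need not be compact.

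\begin{Corollary}
Let $\varphi$ be a linear fractional self-map of $\D$, and let $v$ be a real Lipschitz function on $\overline\D$ vanishing on $\T$.
If $\psi\in H^\infty$ and $\abs\psi^2\le e^{v\circ\varphi}$ on $\T$, then
$$
\norm{\Lambda(\psi W_\varphi)}\le\exp\Big(\frac1{16\pi}\int_\D\abs{\nabla v}^2\,dx\,dy\Big).
$$
The constant $1/16\pi$ is sharp.
\end{Corollary}

\begin{proof}
Let $U=\varphi(\D)$.
We have $\norm{\psi W_\varphi f}^2\le\frac1{2\pi}\int_{\partial U}\abs f^2e^v\,ds$, so it is enough to estimate the max-min values of this quadratic form.
If $U=r\D$, it is the form of $L_\mu$ with $d\mu=re^{h}dm$ and $h(z)=v(rz)$.
All terms in the sum rule are nonnegative, so
$$
\sum_{n<N}\log\lambda_n\le N\hat h(0)-N^2\log\frac1r+\cE(h)\le\frac{\hat h(0)^2}{4\log(1/r)}+\cE(h).
$$
By Fourier expansion, the right side is $1/8\pi$ times the Dirichlet integral of the function that agrees with $v$ on $\T\cup r\T$ and is harmonic elsewhere in $\D$.
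Dirichlet's principle gives the bound.
Equality holds when $v=-\log\abs{B_Q}^2$ on $r\le\abs z\le1$, $v$ is harmonic in $r\D$, and $\abs\psi^2=e^{v\circ\varphi}$.

By M\"obius invariance the bound holds whenever $\overline U\subset\D$.
In general, apply it to the disks $tU$ and let $t\uparrow1$.
The forms converge on polynomials, so each max-min value for $U$ is at most the lower limit of those for $tU$.
\end{proof}

\section{Singular values as action variables}\label{secPoisson}

We identify $\T$ with $\R/2\pi\mathbb Z$ when convenient.
The operator $\cK$ is principal value convolution with the odd kernel
$$
\kappa(x)=2\sum_{k\ge1}(1-q^k)\sin kx=\frac{(1-q)^2\cot(x/2)}{1-2q\cos x+q^2}.
$$
The differential of a smooth function $F$ at $\mu$ is given by pairing with a function $\nabla F\in C^\infty(\T)$.
Its value at $x$ is the one-sided derivative of $F$ in the direction $\delta_x$, so it does not depend on the local extension of $F$.
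Define
\begin{multline}\label{eqnBracket}
\{F,G\}(\mu)=\frac12\iint\big(\nabla F(x)\nabla G(y)-\nabla F(y)\nabla G(x)\big)\\
\times\kappa(x-y)\,d\mu(x)\,d\mu(y).
\end{multline}
The integrand extends smoothly across the diagonal, so this makes sense for every measure.
Each $C^k$ norm of the integrand is controlled by Sobolev norms of $\nabla F$ and $\nabla G$.
Extending $F$ and $G$ to $\cH^{-s'}$, with $s'$ large compared to $s$, therefore gives a $C^\infty$ local extension of $\{F,G\}$ to $\cH^{-s}$.
Thus $\{F,G\}$ is again smooth.

If $d\mu=e^vdm$ with $v$ smooth, then $\delta F/\delta v=e^v\nabla F$ and
\begin{equation}\label{eqnConstantBracket}
\{F,G\}=\int\frac{\delta F}{\delta v}\;\cK\frac{\delta G}{\delta v}\,dm .
\end{equation}
This is the bracket of \cite{ST}, up to a constant factor.
It has constant coefficients in $v$, so the Jacobi identity holds at such measures, and by continuity at all measures.

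\begin{Theorem}\label{thmCanonical}
On $\cM_N$, for all indices at most $N$,
\begin{equation}\label{eqnActions}
\{\lambda_j,\lambda_n\}=0,\qquad
\{\zeta_j,\log\lambda_n\}=\begin{cases}i\zeta_j,&j>n,\\0,&j\le n,\end{cases}
\end{equation}
and
\begin{equation}\label{eqnCanonical}
\{\zeta_j,\zeta_k\}=0,\qquad\{\zeta_j,\overline{\zeta_k}\}=i\delta_{jk}.
\end{equation}
\end{Theorem}

\begin{proof}
By density we may work on $\cM$.
Fix $n$ and $\mu\in\cM$, and put $S_t=Se^{it\Pi_n}$.
Since $\Pi_n$ commutes with $L$, the triple $(L,S_t,1)$ is a model.
Let $\mu_t$ be its measure.
The normalized eigenvectors of this model are $f_j$ for $j\le n$ and $e^{it}f_j$ for $j>n$.
So $\mu\mapsto\mu_t$ is the flow that fixes all eigenvalues and multiplies $\zeta_j$ by $e^{it}$ exactly when $j>n$.
The relations \eqref{eqnActions} will follow once we show that
\begin{equation}\label{eqnHamiltonian}
\frac d{dt}F(\mu_t)=\{F,\log\lambda_n\}(\mu_t)
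\end{equation}
for all smooth $F$.

By \eqref{eqnMoments}, $c_k(\mu_t)$ is a trigonometric polynomial in $t$ of degree at most $\abs k$, bounded by $c_0$.
Bernstein's inequality shows that $t\mapsto\mu_t$ is $C^1$ in $\cH^{-2}$.
Both sides of \eqref{eqnHamiltonian} are thus continuous linear functionals of $\nabla F$, and it suffices to treat $F=c_k$, $k\ge0$, at $t=0$.

Write $\lambda=\lambda_n$, $g(z)=f_n(rz)$ and $p_j=\int\overline z^{\,j}g\,d\mu$.
The eigenvalue equation reads
\begin{equation}\label{eqnEigen}
r^jp_j=\lambda\hat f_n(j),\qquad j\ge0 .
\end{equation}
Differentiating \eqref{eqnMoments}, and using \eqref{eqnEigen} and $\ip{LS^lf_n,1}=r^lp_{-l}$, we get
$$
\frac{dc_k}{dt}\Big|_{t=0}=ir^{-k}\sum_{l=1}^k\ip{LS^lf_n,1}\ip{z^{k-l},f_n}=\frac i\lambda\sum_{l=1}^kp_{-l}\,\overline{p_{k-l}} .
$$
So we must prove that
\begin{equation}\label{eqnKey}
\{c_k,\lambda\}=i\sum_{l=1}^kp_{-l}\,\overline{p_{k-l}} .
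\end{equation}

Both sides are continuous in $\mu$, and we may assume $d\mu=u\,dm$ with $u$ smooth and positive.
Split $p=gu$ as $p_++p_-$, into its parts with nonnegative and negative frequencies.
By \eqref{eqnEigen}, $g(z)=\lambda^{-1}p_+(qz)$.
First order perturbation theory gives $\nabla\lambda=\abs g^2$.
Put $\rho=u\nabla\lambda=\overline gp$.
For $j\ge0$, the $j$th Fourier coefficients of $\rho$ and of $\overline gp_+$ both equal
$$
\lambda^{-1}\sum_{l\ge0}q^l\,\overline{p_l}\,p_{l+j},
$$
while that of $g\overline{p_+}$ is $q^j$ times this number.
Hence
$$
\cK\rho=i\,(g\overline{p_+}-\overline gp_+),
$$
because both sides are real and have the same coefficients for $j\ge0$.
Multiplying by $u$,
$$
u\,\cK\rho=i\,(p\overline{p_+}-\overline pp_+)=i\,(p_-\overline{p_+}-\overline{p_-}p_+).
$$
By \eqref{eqnConstantBracket}, $\{c_k,\lambda\}$ is the integral of this function against $z^k$.
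The last term has only positive frequencies and contributes nothing.
This proves \eqref{eqnKey}, and with it \eqref{eqnHamiltonian} and \eqref{eqnActions}.

For \eqref{eqnCanonical} we may assume $\zeta_j\zeta_k\ne0$, since such measures are dense by Theorem \ref{thmInverse}.
Write $\zeta_j=\sqrt{I_j}e^{i\theta_j}$.
From \eqref{eqnActions} we have $\{I_j,I_k\}=0$ and $\{\theta_j,I_k\}=\delta_{jk}$.
It remains to show that the single-valued function $\Theta=\{\theta_j,\theta_k\}$ vanishes.

The brackets $\{\theta_j,\log\lambda_n\}$ are constant, so $\{\Theta,\log\lambda_n\}=0$ by the Jacobi identity.
Thus $\Theta$ is invariant under all the flows \eqref{eqnHamiltonian}.
Two consecutive flows, run in opposite directions, rotate a single coordinate.
By continuity and Theorem \ref{thmInverse}, $\Theta$ is therefore independent of all the phases.
In particular $\Theta(\check\mu)=\Theta(\mu)$, where $\check\mu$ is the reflection of $\mu$.
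But reflection changes the signs of $\theta_j$, of $\theta_k$, and of the bracket, since $\kappa$ is odd.
Hence also $\Theta(\check\mu)=-\Theta(\mu)$, and $\Theta=0$.
\end{proof}

The Hamiltonian $c_0=\mu(\T)$ generates $\partial_tu=u\,\cK u$, which is the Benjamin-Ono equation with discrete Laplacian of \cite{ST}, up to a factor $i$ in the time.
By a solution in $\cM$ we mean a continuous curve $\mu_t \in \cM$ such that, for all $h\in C^\infty(\T)$,
\begin{equation}\label{eqnWeak}
\frac d{dt}\int h\,d\mu_t=\frac12\iint\big(h(x)-h(y)\big)\kappa(x-y)\,d\mu_t(x)\,d\mu_t(y).
\end{equation}

\begin{Corollary}\label{corFlow}
Every measure in $\cM$ is the initial value of a unique solution $\R\to\cM$.
Along it the $\lambda_n$ are constant, and
$$
\zeta_n(\mu_t)=e^{i\omega_nt}\zeta_n(\mu_0),\qquad\omega_n=(1-q)(\lambda_0+\dots+\lambda_{n-1}).
$$
\end{Corollary}

\begin{proof}
A solution has constant mass and satisfies $dc_k/dt=O(\abs k)$, so it is $C^1$ in $\cH^{-2}$.
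Hence $dF/dt=\{F,c_0\}$ for all smooth $F$.
Expanding the reproducing kernel of $H^2$ in the basis $f_n$ gives
$$
\nabla c_0=1=(1-q)\sum_n\abs{f_n(rz)}^2=(1-q)\sum_n\nabla\lambda_n,
$$
with convergence in $C^\infty(\T)$.
The stated formulas, and so uniqueness, follow from \eqref{eqnActions}.

For existence, run the commuting flows \eqref{eqnHamiltonian} with $n\le N$ at the speeds $(1-q)\lambda_n$.
The resulting curve is Hamiltonian for $(1-q)\sum_{n\le N}\lambda_n$.
As $N\to\infty$ it converges to the curve in the statement, by Theorem \ref{thmInverse}.
The gradients of the Hamiltonians along these curves are diagonal values of kernels dominated by $(1-q)/(1-qz\overline w)$.
They converge pointwise to $1$, since each $f_n$ is continuous in $\mu$, and by Cauchy's estimates they are bounded in every $C^k$ norm.
We may thus pass to the limit in the integrated equation of motion to obtain \eqref{eqnWeak}.
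\end{proof}

\section{Multiplicative chaos and the Poisson process}\label{secChaos}

Fix $0<a<1$, and let $\xi_k,\xi_k'$ be independent standard real Gaussians.
The field \eqref{eqnCovariance} is
$$
X(x)=\sum_{k\ge1}\sigma_k(\xi_k\cos kx+\xi_k'\sin kx),\qquad\sigma_k^2=2a\,\frac{1-q^k}k .
$$
Let $\eta$ be a smooth, even, compactly supported probability density on $\R$, and let $X_\epsilon$ be the convolution of $X$ with $\epsilon^{-1}\eta(\cdot/\epsilon)$.
This replaces $\sigma_k$ by the rapidly decreasing sequence $\sigma_{k,\epsilon}=\sigma_k\hat\eta(\epsilon k)$.
Put
$$
dM_\epsilon=\exp\big(X_\epsilon-\tfrac12\E X_\epsilon^2\big)\,dm .
$$
We use only the following standard facts on subcritical chaos (see \cite{Ber,RV}).
As $\epsilon\to0$, the measures $M_\epsilon$ converge weakly, in probability, to a random measure $M$ with $\E M(\T)=1$.
Almost surely $M$ is non-zero and has no atoms, and in particular $M\in\cM$.

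\begin{Theorem}\label{thmChaos}
The variables $\zeta_n(M)$ are independent, and $\zeta_n(M)$ has density $\frac n{\pi a}e^{-n\abs\zeta^2/a}$ on $\C$.
There is a Poisson process $T_1<T_2<\cdots$ of unit intensity on $(0,\infty)$, determined by the moduli $\abs{\zeta_n(M)}$, such that almost surely
$$
\lambda_n(M)=\frac{(1-q)^{-a}}{\Gamma(1-a)}\,q^n\,T_{n+1}^{-a},\qquad n\ge0 .
$$
\end{Theorem}

Together with \eqref{eqnBasic}, this gives Theorem \ref{thmB}.
The previous sections suggest why it should be true.
Formally $X$ has density $\exp(-\cE(X)/a)$, the sum rule turns this into $\exp(-\sum n\abs{\zeta_n}^2/a)$, and canonical transformations preserve volume.
This is not a proof, since $\cE(X)=\infty$ and $M$ is singular.
We use instead the classical KMS condition, which expresses the Gibbs property through Poisson brackets alone (see \cite{AS} for its use with Hamiltonian equations).
It survives the passage to $M$ because \eqref{eqnBracket} is defined for singular measures.

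For a smooth function $G$, let $DG(\mu)$ be the derivative of $G$ at $t=0$ along the rotations of $\mu$ by $e^{it}$.
We saw in Section \ref{secInverse} that $D\zeta_n=in\zeta_n$.

\begin{Lemma}\label{lemKMS}
Let $F=F_0(\zeta_1,\dots,\zeta_N)$ and $G=G_0(\zeta_1,\dots,\zeta_N)$, where $F_0,G_0\in C_c^\infty(\C^N)$.
Then
$$
\E\big[F(M)\,DG(M)\big]=a\,\E\big[\{G,F\}(M)\big].
$$
\end{Lemma}

\begin{proof}
We first record some uniform bounds.
A probability measure in $\cM_N$ with $I_1,\dots,I_N\le C$ has $\lambda_0\ge1$, and so $\lambda_N\ge q^Ne^{-NC}$.
These measures therefore form a compact subset of $\cM_N$.
Since $F$ and $G$ are invariant under scaling of $\mu$, it follows that $DG$ and the $C^1$ norms of $\mu(\T)\nabla F$ and $\mu(\T)\nabla G$ are bounded on $\cM$.
For the same reason, $F(M_\epsilon)$ and $G(M_\epsilon)$ have bounded first and second derivatives with respect to each pair $(\xi_k,\xi_k')$.

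Write $\partial_k$ and $\partial_k'$ for these derivatives, and evaluate everything at $M_\epsilon$.
Then
$$
\partial_kF=\sigma_{k,\epsilon}\int\cos kx\;\nabla F\,dM_\epsilon,\qquad
\partial_k'F=\sigma_{k,\epsilon}\int\sin kx\;\nabla F\,dM_\epsilon .
$$
Rotating $M_\epsilon$ through the angle $t$ rotates $(\xi_k,\xi_k')$ through $kt$, so
$$
DG=\sum_{k\ge1}k\,(\xi_k\,\partial_k'G-\xi_k'\,\partial_kG),
$$
with convergence in $L^1$.
In the Gaussian integration by parts the second derivatives of $G$ cancel, and we obtain
\begin{align*}
\E[F\,DG]&=\sum_kk\,\E\big[\partial_kF\,\partial_k'G-\partial_k'F\,\partial_kG\big]\\
&=a\,\E\iint\nabla G(x)\nabla F(y)\,\kappa_\epsilon(x-y)\,dM_\epsilon(x)\,dM_\epsilon(y),
\end{align*}
where
$$
\kappa_\epsilon(x)=2\sum_{k\ge1}(1-q^k)\hat\eta(\epsilon k)^2\sin kx .
$$
As $\kappa_\epsilon$ is odd, the double integral is the expression \eqref{eqnBracket} for $\{G,F\}$ with $\kappa_\epsilon$ in place of $\kappa$.

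The kernel $\kappa_\epsilon$ is a mollification of $\kappa$ at scale $\epsilon$, and its Fourier series shows that it is $O(1/\epsilon)$.
Hence $\abs{\kappa_\epsilon(x)}\le C/\abs x$ for $0<\abs x\le\pi$, uniformly in $\epsilon$, and $\kappa_\epsilon\to\kappa$ uniformly away from $0$.
Pass to a sequence along which $M_\epsilon\to M$ almost surely, and normalize all measures to have mass one.
The antisymmetrized integrands are bounded by a deterministic constant, and they converge uniformly outside any neighborhood of the diagonal.
Since $M$ has no atoms, the diagonal is null for $M\otimes M$.
So the double integrals converge almost surely to $\{G,F\}(M)$.
Bounded convergence on both sides finishes the proof.
\end{proof}

The lemma concerns only the normalized measure.
To recover the total mass we need one more deterministic observation.
For $\mu\in\cM$, put
$$
y_n(\mu)=\log\big(q^{-n}\lambda_n(\mu)\big),\qquad Y(\mu)=\limsup_{n\to\infty}\big(y_n(\mu)+a\log n\big).
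$$

\begin{Lemma}\label{lemTail}
If $h$ is a real trigonometric polynomial of mean zero, then $Y(e^h\mu)=Y(\mu)$.
\end{Lemma}

\begin{proof}
Let $Q\in\cQ_d$.
By \eqref{eqnBlaschke}, the compression of $L_\mu$ to $B_QH^2$ is unitarily equivalent to $q^dL_{e^{-v_Q}\mu}$.
This subspace has codimension $d$, so the min-max principle gives
$$
y_{n+d}(\mu)\le y_n(e^{-v_Q}\mu)\le y_n(e^h\mu)+\norm{h+v_Q}_\infty .
$$
Let $n\to\infty$, and then let $v_Q\to-h$.
We find that $Y(\mu)\le Y(e^h\mu)$.
The same inequality for $e^h\mu$ and $-h$ gives equality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmChaos}]
Fix $n\le N$ and $F_0\in C_c^\infty(\C^N)$, and choose $G_0$ equal to $\zeta_n$ near the support of $F_0$.
Then $F\,DG=in\zeta_nF$, while $\{G,F\}=i\,\partial F_0/\partial\overline{\zeta_n}$ by Theorem \ref{thmCanonical}.
Lemma \ref{lemKMS} thus says that the law $P$ of $(\zeta_1(M),\dots,\zeta_N(M))$ satisfies
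$$
n\int\zeta_nF_0\,dP=a\int\frac{\partial F_0}{\partial\overline{\zeta_n}}\,dP .
$$
In other words, the distribution $\exp\big(\sum_{k\le N}k\abs{\zeta_k}^2/a\big)P$ on $\C^N$ is annihilated by every $\partial/\partial\overline{\zeta_n}$.
Being real, it is constant.
This proves the first assertion.

In particular the $I_n/a$ are independent exponential variables with means $1/n$.
For a Poisson process of unit intensity, the variables $\log(T_{n+1}/T_n)$ have this same joint law, and $T_N/N\to1$ almost surely.
Hence the limits
$$
T_n=\lim_{N\to\infty}N\exp\Big(-\frac1a\sum_{k=n}^{N-1}I_k\Big)
$$
exist almost surely and form such a process.
Since
$$
y_{n-1}-y_n=I_n=a\log(T_{n+1}/T_n),
$$
the quantity $y_n+a\log T_{n+1}$ does not depend on $n$.
Letting $n\to\infty$ identifies it with $Y(M)$, so that
$$
\lambda_n(M)=e^{Y(M)}q^n\,T_{n+1}^{-a}.
$$

It remains to compute $Y(M)$.
Let $h_K$ be the sum of the first $K$ terms of $X$, and let $h_{K,\epsilon}$ be its mollification.
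The measure $e^{-h_K}M$ is the limit in probability of $e^{-h_{K,\epsilon}}M_\epsilon$, so it is almost surely a function of the $\xi_k,\xi_k'$ with $k>K$.
By Lemma \ref{lemTail}, $Y(M)=Y(e^{-h_K}M)$ for every $K$.
Kolmogorov's zero-one law shows that $Y(M)$ is almost surely a constant $Y$.
Finally, taking expectations in \eqref{eqnBasic} gives
$$
1=(1-q)\,e^Y\sum_{n\ge0}q^n\,\frac{\Gamma(n+1-a)}{n!}=e^Y\,\Gamma(1-a)\,(1-q)^a. \qedhere
$$
\end{proof}

The theorem gives the joint law of all components of $\Phi(M)$, so Remark \ref{remExplicit} reconstructs $M$ from a sequence of independent Gaussians without any regularization.
The phases of the $\zeta_n(M)$ are uniform, independent of each other, and independent of the eigenvalues.
Combining this with Corollary \ref{corFlow}, we obtain the following.

\begin{Corollary}
The law of $M$ is invariant under the flow of $\partial_tu=u\,\cK u$.
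\end{Corollary}

\begin{Remark}
As $a\uparrow1$, the measure $\Gamma(1-a)M$ converges in probability to a constant multiple of the critical chaos; see \cite[\S3]{Powell}.
Since the $\lambda_n$ and $\zeta_n$ are continuous, the laws in Theorem \ref{thmChaos} pass to this limit.
With this normalization, the critical total mass has the law of $\sum_{n\ge1}q^{n-1}/T_n$.
\end{Remark}

The relation $S^*LS=qL$ underlies both the inverse theorem and the Poisson law, and it is special to interior circles.

\begin{Question}
Is there a version of Theorem \ref{thmA} for a circle tangent to $\T$, where the restriction operator can have continuous spectrum, or for the Jordan curves considered in \cite{PT}?
\end{Question}

\end{document}
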